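\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\dd}{\mathsf d}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\re}{\operatorname{Re}}

\title{Statistics of multipliers without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

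\begin{abstract}
We count periodic orbits of a rational map by period, with the modulus and the argument of the multiplier confined to prescribed windows. Sharp and Stylianou found an asymptotic formula for hyperbolic maps and sub-exponentially shrinking windows. We prove this formula for every rational map other than the power, Chebyshev and Latt\`es maps, with relative error $O(1/n)$ and for exponentially shrinking windows. It holds for all Lyapunov exponents up to the phase transition of the pressure function, and we show that it fails beyond it.
\end{abstract}

\maketitle

\section{Introduction}

The distribution of periodic orbits is well understood for uniformly hyperbolic systems. There transfer operators give asymptotic counts, and the method of Dolgopyat \cite{dol} gives error terms. Much less is known once hyperbolicity is dropped. We show here that, for rational maps, one of the finest of these counting results needs no hyperbolicity at all.

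Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$, and let $\mathcal P_n$ be the set of its periodic orbits of exact period $n$. An orbit $\tau\in\mathcal P_n$ through a point $z$ has \emph{multiplier} $\lambda(\tau)=(f^n)'(z)$ and, if this is non-zero, \emph{holonomy} $\hat\lambda(\tau)=\lambda(\tau)/|\lambda(\tau)|\in\mathbb S^1$. For hyperbolic $f$, Oh and Winter \cite{ow} counted orbits ordered by $|\lambda(\tau)|$ and proved that their holonomies equidistribute. Sharp and Stylianou \cite{ss} fixed the period instead. For $\alpha\in\R$, a bounded interval $I$ and an arc $S\subset\mathbb S^1$, they studied
\[
\pi(n,\alpha,I,S):=\#\{\tau\in\mathcal P_n:\ \log|\lambda(\tau)|-n\alpha\in I,\ \hat\lambda(\tau)\in S\}.
\]
Write $\ell$ for Lebesgue measure and $\nu$ for normalised Haar measure on $\mathbb S^1$. Suppose that $f$ is hyperbolic, that $J$ lies in no circle, and that $\alpha$ is interior to the interval $\mathcal I_f$ of Lyapunov exponents of invariant measures on $J$. Their theorem is that
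\begin{equation}\label{eq:ss}
\pi(n,\alpha,I,S)\sim\frac{\nu(S)}{\sigma_\alpha\sqrt{2\pi}}\int_Ie^{t_\alpha x}\,dx\;\frac{e^{H(\alpha)n}}{n^{3/2}}\qquad\text{as }n\to\infty,
\end{equation}
for suitable constants $\sigma_\alpha$, $t_\alpha$, $H(\alpha)$, and they allow $I$ and $S$ to shrink sub-exponentially. Li and Shi \cite{ls} have since proved an analogue for Birkhoff sums of H\"older potentials over expanding Thurston maps, again with sub-exponential shrinking. That result does not apply to multipliers, because $\log|f'|$ is singular at critical points.

Call $f$ \emph{integrable} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to sign, or to a Latt\`es map. For these maps all but finitely many orbits have the same exponent, so they must be excluded. No other condition on the dynamics is needed.

\begin{theorem}\label{thm:intro}
Let $f$ be a non-integrable rational map of degree $d\ge2$ whose Julia set is not contained in a circle. There is an open interval $(\alpha_-,\alpha_+)$, containing the Lyapunov exponent of the measure of maximal entropy, such that \eqref{eq:ss} holds for every $\alpha\in(\alpha_-,\alpha_+)$ and all $I$, $S$ of positive length.
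\end{theorem}

Thus $f$ may have recurrent critical points and parabolic, Siegel or Cremer cycles, and it may be infinitely renormalisable. Theorem \ref{thm:main} below adds error terms and exponentially shrinking windows, and also treats Julia sets contained in a circle. Theorem \ref{thm:sharp} shows that the range of $\alpha$ is sharp, except possibly for its endpoints.

Along the way we prove that the geometric pressure is real analytic between its phase transitions. This was shown for negative parameters by Makarov and Smirnov \cite{ms}, and by Przytycki and Rivera-Letelier \cite{pr} for maps which have arbitrarily small nice couples and expand away from critical points. Periodic orbits bring a further difficulty, since they might occur in large bunches; Przytycki \cite{prz} has excluded this for quadratic polynomials. Lemma \ref{lem:per} avoids the issue for the orbits that concern us.

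Several ideas in the proof come from earlier work. Lemma \ref{lem:count} is a variant of the count of bad pull-backs in \cite{pr}. The sets in Proposition \ref{prop:scheme} are modelled on the nice couples of \cite{pr} and the nested sets of Pinheiro \cite{pin}. The decay estimates follow \cite{dol,ow}, but our measures need not be doubling. We get round this by counting the times at which cancellation occurs along an orbit, in the spirit of Tsujii and Zhang \cite{tz}; see \cite{arw,bs,gou} for other approaches. The final Fourier argument follows \cite{ss}. Exponentially shrinking intervals were treated for hyperbolic flows by Petkov and Stoyanov \cite{ps}.

\section{Rational maps}

Discs $B(x,r)$, distances and the norms $|Df^n|$ refer to the metric $|dz|/(1+|z|^2)$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. The letters $c$ and $C$ denote positive constants which may change from line to line.

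A finite set $F\subset J$ which contains every non-critical preimage of each of its points has at most four elements \cite[Lemma 1]{gprr}. Hence there is a largest such set, which we call $E$. It is empty for most maps, including all hyperbolic ones. Let $\chi_-$ and $\chi_+$ be the infimum and supremum of $\frac1n\log|\lambda(\tau)|$ over all $n$ and all repelling $\tau\in\mathcal P_n$ disjoint from $E$.

For an ergodic probability measure $\mu$ on $J$, let $h(\mu)$ be its entropy and let $\chi(\mu)=\int\log|Df|\,d\mu$. Define
\[
P(t):=\sup\{h(\mu)-t\chi(\mu):\mu\text{ ergodic},\ h(\mu)>0\},\qquad H(\alpha):=\inf_{t\in\R}\,(P(t)+t\alpha).
\]
We use the following form of Katok's theorem. It follows from Ruelle's inequality and \cite[Theorem 11.6.1]{pu}.

\begin{itemize}
\item[(K)] If $\mu$ is ergodic and $h(\mu)>0$, then $\chi(\mu)>0$. For each $\e>0$ there are arbitrarily large $n$ for which $f^n$ has at least $e^{n(h(\mu)-\e)}$ fixed points $p\in J$ with $|\frac1n\log|Df^n(p)|-\chi(\mu)|<\e$.
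\end{itemize}

In particular $\chi(\mu)\in[\chi_-,\chi_+]$. So $P$ is convex and Lipschitz, $P(t)+t\chi_-$ is non-increasing, and $P(t)+t\chi_+$ is non-decreasing. Put $P_0(t):=\max\{-t\chi_-,-t\chi_+\}$. Since $P(0)=\log d$, the set
\[
(t_-,t_+):=\{t\in\R:P(t)>P_0(t)\}
\]
is an open interval containing $0$. We shall see that $P=P_0$ outside it. When $E=\emptyset$, it follows from \cite[\S2]{pr} that $P$ is the usual geometric pressure and $[\chi_-,\chi_+]=\mathcal I_f$, and from \cite{ms} that $t_-=-\infty$. When $f$ is hyperbolic we also have $t_+=\infty$, and $H$ is the function used in \cite{ss}.

\begin{theorem}\label{thm:main}
Let $f$ be a non-integrable rational map of degree at least $2$. Then $P$ is real analytic on $(t_-,t_+)$ with $P''>0$, so that $-P'$ maps $(t_-,t_+)$ bijectively onto an interval $(\alpha_-,\alpha_+)\subset(\chi_-,\chi_+)$. For $\alpha$ in this interval, define $t_\alpha$ and $\sigma_\alpha>0$ by $P'(t_\alpha)=-\alpha$ and $\sigma_\alpha^2=P''(t_\alpha)$.

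Given compact sets $A\subset(\alpha_-,\alpha_+)$ and $K\subset\R$, there is $\delta>0$ such that
\begin{equation}\label{eq:main}
\pi(n,\alpha,I,S)=\Big(1+O\Big(\frac1n\Big)\Big)\frac{\nu(S)}{\sigma_\alpha\sqrt{2\pi}}\int_Ie^{t_\alpha x}\,dx\;\frac{e^{H(\alpha)n}}{n^{3/2}}+O\big(e^{(H(\alpha)-\delta)n}\big),
\end{equation}
uniformly over $\alpha\in A$, intervals $I\subset K$ and arcs $S$. If $J$ is contained in a circle, this is asserted only for $S=\mathbb S^1$.
\end{theorem}

In particular, \eqref{eq:ss} holds with relative error $O(1/n)$ whenever $\ell(I)\nu(S)\ge e^{-\delta n/2}$. This is stronger than \cite{ss} even for hyperbolic maps. Some exponential restriction is necessary, since $\pi$ is an integer. We do not determine the best $\delta$.

Uniformity in $\alpha$ gives a central limit theorem. For expanding circle maps, such a theorem is proved in \cite{dfkll}.

\begin{corollary}\label{cor:clt}
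Let $f$ and $S$ be as in Theorem \ref{thm:main}, with $\nu(S)>0$. Let $\alpha_0$ be the Lyapunov exponent of the measure of maximal entropy. Then, for $a<b$,
\[
\#\Big\{\tau\in\mathcal P_n:\frac{\log|\lambda(\tau)|-n\alpha_0}{\sigma_{\alpha_0}\sqrt n}\in[a,b],\ \hat\lambda(\tau)\in S\Big\}\sim\frac{d^n}{n}\,\frac{\nu(S)}{\sqrt{2\pi}}\int_a^be^{-u^2/2}\,du .
\]
\end{corollary}

One would like \eqref{eq:ss} to hold on all of $(\chi_-,\chi_+)$. However, $\alpha_->\chi_-$ whenever $P$ has a corner at $t_+$, and this happens for some quadratic polynomials \cite{cr}. The formula then fails on the missing range.

\begin{theorem}\label{thm:sharp}
Let $f$ be non-integrable and let $\alpha\in(\chi_-,\chi_+)\setminus[\alpha_-,\alpha_+]$. Then $H(\alpha)>0$ and, for every bounded interval $I$,
\[
\sum_{n\ge1}n\,\pi(n,\alpha,I,\mathbb S^1)\,e^{-H(\alpha)n}<\infty .
\]
In particular, $\pi(n,\alpha,I,S)$ is not asymptotic to any positive multiple of $e^{H(\alpha)n}n^{-3/2}$.
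\end{theorem}

If $\alpha\notin[\chi_-,\chi_+]$ and $\alpha>0$, the count vanishes for large $n$. We do not decide what happens at $\alpha=\alpha_\pm$.

\section{Inducing for rational maps}

In this section $f$ is any rational map of degree $d\ge2$. We construct a countable conformal iterated function system which has exponential tails and accounts for all but a negligible set of periodic orbits.

\subsection{Regular times}

For $x\in J$ write $x_j=f^j(x)$. A \emph{branch of order $n$} on a disc is a holomorphic map $g$ with $f^n\circ g=\mathrm{id}$, and we write $n(g)=n$. Two branches of the same order which agree at one point agree on the intersection of their discs.

Fix a small $r_0>0$. Let $\rad(x,n)$ be the largest $R\le r_0$ such that some branch of order $n$ on $B(x_n,R)$ sends $x_n$ to $x$, and let it be $0$ if there is no such branch. Note that $\rad(x_k,n-k)\ge\rad(x,n)$. We call $n$ an \emph{$r$-regular time} for $x$ if $\rad(x,n)\ge r$.

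Every disc of radius $r_0$ misses one of two fixed cycles of period at least $3$, and branches on the disc omit that cycle. The theorems of Montel and Koebe therefore give the following standard facts about a branch $g$ on $B(y,R)$, where $y\in J$ and $R\le r_0$.
\begin{itemize}
\item[(F1)] On $B(y,R/2)$, the distortion of $g$ is at most $C_1$ and $|Dg|\le C_1/R$. Here $C_1$ depends only on $f$.
\item[(F2)] For fixed $R$, we have $|Dg|\to0$ on $B(y,R/2)$ as $n(g)\to\infty$, uniformly in $y$ and $g$.
\end{itemize}
For (F2), a non-constant limit would contradict the fact that high iterates of any open set meeting $J$ cover $J$. We record three consequences.
\begin{itemize}
\item[(F3)] Suppose that $\rad(x,n)\ge R$, with branch $g$. Let $x'=g(y)$, where $y\in J\cap B(x_n,\eta R)$ and $\eta\le1/2$. Then $\dist(x_j,x'_j)=O(\eta)$ and $\rad(x',j)=\rad(x,j)+O(\eta)$ for $0\le j\le n$.
\item[(F4)] Given $r,r'>0$ there is $n_1$ such that, if $\rad(x,k)\ge r'$, $\rad(x_k,j)\ge2r$ and $j\ge n_1$, then $\rad(x,k+j)\ge r$.
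\item[(F5)] If $\rad(x,n)\ge r$, then $\dist(x_n,E)\ge\min\{r/2,\ r\dist(x,E)/C_1\}$.
\end{itemize}
For (F3), the connected set $f^jg(B(x_n,\eta R))$ has diameter $O(\eta)$ by (F1). A branch of order $j$ on a disc containing this set sends $x_j$ to $x$ if and only if it sends $x'_j$ to $x'$. Statement (F4) follows from (F2). Statement (F5) follows from (F1), because branches map points of $E$ to $E$.

\begin{lemma}\label{lem:count}
For each $\e>0$ there are $r,\theta,C>0$ such that, for all $y\in J$ and $0\le L\le n$,
\[
\#\{x_L:\ x_n=y\text{ and }x\text{ has at most }\theta n\ r\text{-regular times in }(L,n)\}\le Ce^{\e n}.
\]
The same then holds for every smaller $r$.
\end{lemma}

\begin{proof}
We reconstruct the orbit backwards from time $n$, stopping on reaching a time at most $L$. If the current time $k$ equals $n$ or is $r$-regular, we move to $k-1$. There are at most $d$ choices for $x_{k-1}$.

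Otherwise we make a \emph{critical step}, to the largest $k'<k$ with $\rad(x_{k'},k-k')<r$. There is a branch $g$ on $B(x_k,r)$ sending $x_k$ to $x_{k'+1}$. The component of $f^{-1}(g(B(x_k,r)))$ containing $x_{k'}$ contains a critical point $c$, as otherwise $g$ could be pulled back once more. Since $g(f^{k-k'}(c))=f(c)$, the branch $g$ is determined by $x_k$, $k-k'$ and $c$. Given $x_k$ and $k'$, this leaves at most $d(2d-2)$ choices for $x_{k'}$.

Fix $M$ and call a critical step \emph{short} if $k-k'\le M$. For a short step, $\dist(c,x_{k'})\to0$ uniformly as $r\to0$. So if $r$ is small, then $c\in J$. Moreover, consecutive short steps $k\to k'\to k''$ with critical points $c',c''$ satisfy $f^{k'-k''}(c'')=c'$, because these two points are close and belong to a fixed finite set. No critical point in $J$ is periodic, so at most $2d-2$ short steps occur in a row.

The total number of steps is therefore at most $q=(2d-1)(\theta n+n/M+2)$. The set in question has at most $\sum_{i\le q}\binom ni(2d^2)^i$ elements. This is $O(e^{\e n})$ when $\theta$ and $1/M$ are small.
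\end{proof}

Let
\[
\Per_n:=\{p\in J\setminus E:\ f^n(p)=p,\ |Df^n(p)|\ge n\}.
\]
For $p\in\Per_n$ put $\rad(p)=\rad(p,n)$, and let $g_p$ be the branch of order $n$ on $B(p,\rad(p))$ which fixes $p$.

\begin{lemma}\label{lem:per}
The following hold for large $n$.
\begin{enumerate}
\item A point $p\in\Per_n$ is determined by any pair $(y,g_p(y))$ with $y\in B(p,\rad(p)/4)$.
\item We have $\dist(p,E)\ge\rad(p)/2$ for $p\in\Per_n$.
\item For each $\e>0$ there are $r,\theta>0$ such that all but $O(e^{\e n})$ points $p\in\Per_n$ satisfy $\rad(p_j)\ge r$ for more than $\theta n$ indices $j\in[0,n)$. The same then holds for every smaller $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (F1), $g_p$ contracts $B(p,\rad(p)/2)$ towards $p$ by a factor $C_1/n$. Suppose that $p$ and $p'$ give the same pair and $\rad(p)\ge\rad(p')$. Then $p'$ lies in this disc and is fixed by $g_p$, so $p'=p$. If the disc contained a point of $E$, its $g_p$-orbit would lie in $E$ and converge to $p$, which is impossible. This proves (1) and (2).

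For (3), note that $f^n$ is $e^{Cn}$-Lipschitz and $|Df^n(p)|\ge1$. Cauchy's estimates and the inverse function theorem then give $\rad(p)\ge e^{-Cn}$. If $\rad(p)<r_0$, the circle of radius $\rad(p)$ about $p$ contains one of the $O(n)$ critical values of $f^n$.

Fix a small $\eta$. For each such critical value $v$ and each of the $O(n)$ dyadic numbers $R\in[e^{-Cn}/2,r_0]$, choose an $\eta R$-dense subset of $J\cap B(v,2R)$ of bounded size. Add a finite $\eta r_0$-dense subset of $J$. We obtain a set of $O(n^2)$ points which contains, for each $p\in\Per_n$, a point $y$ within $\eta\rad(p)$ of $p$.

Choose $r$ and $\theta$ so that Lemma \ref{lem:count} holds with $2r$, $\theta$ and $\e/3$. Put $x=g_p^2(y)$, so that $x_{2n}=y$. If $j\in(n,2n)$ is $2r$-regular for $x$ and $\eta$ is small, then (F3) gives $\rad(p_j)\ge\rad(p,j)\ge r$. Hence, if $p$ is exceptional in the sense of (3), then $x$ has at most $\theta n$ such times. For each $y$ this leaves $O(e^{2\e n/3})$ possibilities for $x_n=g_p(y)$. Now apply (1).
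\end{proof}

\subsection{A Markov structure}

Choose a repelling periodic point $z_0$ which is not in the forward orbit of a critical point. Choose a non-periodic point of $J\setminus E$ in a linearising neighbourhood of $z_0$. After a M\"obius conjugation, this point is $0$ and, if $J$ lies in a circle, $J\subset\R\cup\{\infty\}$. Fix $R_0\le r_0$ so that $B(0,2R_0)$ lies in that neighbourhood and misses $E$.
\begin{itemize}
\item[(F6)] Every open set $U$ meeting $J$ contains the images of $B(0,R_0)$ under two branches of consecutive positive orders.
\end{itemize}
Indeed, $U$ contains a point of $f^{-M}(z_0)$ for every large $M$. We compose the corresponding local branches with a high iterate of the branch fixing $z_0$.

\begin{proposition}\label{prop:scheme}
Let $0<R\le R_0/2$. For every sufficiently small $\rho$ there are an open set $V$ with $B(0,\rho)\subset V\subset B(0,2\rho)$ and a semigroup $\G$ of branches of positive order on $B(0,R)$ with the following properties.
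\begin{enumerate}
\item Each $g\in\G$ maps $B(0,R)$ into itself and $B(0,4\rho)$ into $V$. On $B(0,4\rho)$ we have $|g'|\le1/100$ and $\sup|g'|\le2\inf|g'|$.
\item Every branch $g$ of positive order on $B(0,2R)$ with $g(V)\cap V\ne\emptyset$ belongs to $\G$.
\item If $g\in\G$, $0\le j<n(g)$ and $h=f^j\circ g$ satisfies $h(V)\cap V\neq\emptyset$, then $h\in\G$.
\item $\G$ is freely generated by a countable family $\{g_a\}_{a\in\A}$, and the sets $g_a(V)$ are disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the set of all branches of positive order on $B(0,R)$, and let $\Delta=B(0,5\rho)$. Call the maps $f^j\circ g$ with $0\le j<n(g)$ the \emph{truncations} of $g$.

Since $0$ is not periodic, any $g\in\mathcal U$ with $g(\Delta)\cap\Delta\ne\emptyset$ has large order when $\rho$ is small. By (F2) we may assume that such a $g$ contracts $\Delta$ by a factor $1/100$, in both the spherical and the Euclidean metric. We may also assume that it maps $B(0,R)$ into itself if it extends to $B(0,2R)$.

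We use the following observation repeatedly. Suppose that $g,\tilde g\in\mathcal U$ and $g(x)=\tilde g(y)$ with $x,y\in\Delta$. If $n(g)=n(\tilde g)$, then $g=\tilde g$. If $n(g)<n(\tilde g)$, then the truncation $h=f^{n(g)}\circ\tilde g$ satisfies $h(y)=x$, and $\tilde g=g\circ h$ on $\Delta$.

Put $W_0=B(0,4\rho)$ and
\[
W_{i+1}=W_0\cup\bigcup\{g(W_i):g\in\mathcal U,\ g(W_i)\cap W_0\ne\emptyset\}.
\]
By induction these sets increase and lie in $\Delta$. Their union $W$ contains every $g(W)$ which meets $W_0$. We claim that
\begin{equation}\label{eq:nest}
g\in\mathcal U,\quad g(W)\cap W\ne\emptyset\quad\Longrightarrow\quad g(W)\subset W .
\end{equation}
Let $x\in W_i$ and $g(x)\in W_{i'}$, and use induction on $i+i'$. The case $g(x)\in W_0$ is clear. Otherwise $g(x)=\tilde g(y)$, where $y\in W_{i'-1}$ and $\tilde g(W)$ meets $W_0$. There are three cases.
\begin{itemize}
\item If $g=\tilde g$, we are done.
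\item If $g=\tilde g\circ h$ with $h(x)=y$, then $h(W)\subset W$ by induction. So $g(W)\subset\tilde g(W)\subset W$.
\item If $\tilde g=g\circ h$ with $h(y)=x$, then again $h(W)\subset W$. So $g(W)\supset\tilde g(W)$ meets $W_0$.
\end{itemize}
This proves \eqref{eq:nest}. It follows that any two sets $g(W)$ with $g\in\mathcal U$ are nested or disjoint. Hence the set
\[
V=B(0,\rho)\cup\bigcup\{g(W):g\in\mathcal U,\ g(W)\cap B(0,\rho)\ne\emptyset\}\subset B(0,2\rho)
\]
contains every $g(W)$ which meets it.

Let $\G$ consist of those $g\in\mathcal U$ with $g(W)\subset V$ such that every truncation $h$ of $g$ with $h(W)\subset V$ maps $B(0,R)$ into itself. Properties (2) and (3) follow at once, and so does (1), by Koebe's theorem.

Let $g_1,g_2\in\G$. A truncation of $g_1\circ g_2$ is either a truncation of $g_2$ or has the form $h\circ g_2$, with $h$ a truncation of $g_1$. In the second case, if $h(g_2(W))\subset V$, then $h(W)$ meets $V$. So $h(W)\subset V$ and $h$ preserves $B(0,R)$. Thus $\G$ is a semigroup.

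Finally, let the $g_a$ be the elements of $\G$ which are not products of two elements. They generate $\G$. If $g_a(V)$ met $g_b(V)$ with $a\ne b$, the observation above and (3) would factorise one of them. So these sets are disjoint, and $\G$ is free.
\end{proof}

We call $\G$ a \emph{system of radius $R$}. For a word $w=w_1\cdots w_j$ in $\A$, write $|w|=j$, $g_w=g_{w_1}\circ\dots\circ g_{w_j}$ and $n(w)=n(g_w)$. Let $x_w\in J\cap V$ be the fixed point of $g_w$, and put $\lambda_w=1/g_w'(x_w)$. By (F6), the points $x_w$ are dense in $J\cap V$ and the orders $n(a)$ have no common factor. A periodic orbit is \emph{captured} if it contains some $x_w$. A word is \emph{primitive} if it is not a proper power.

\begin{lemma}\label{lem:code}
Sending $w$ to the orbit of $x_w$ gives a bijection from primitive words, up to cyclic permutation, to captured orbits. The orbit has exact period $n(w)$ and multiplier $\lambda_w$.
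\end{lemma}

\begin{proof}
Let $p=x_w$ have exact period $n$. By Proposition \ref{prop:scheme}(3), the branch of order $n$ fixing $p$ lies in $\G$. Every element of $\G$ fixing $p$ is a power of it. So it equals $g_w$ exactly when $w$ is primitive.

Cyclic permutations of $w$ clearly give the same orbit. Conversely, let $w,w'$ be primitive with $x_{w'}=f^j(x_w)$ and $0<j<n$. Let $h_1$ be the truncation of $g_{w'}$ of order $j$, and $h_2$ the truncation of $g_w$ of order $n-j$. Then $h_1(x_{w'})=x_w$ and $h_2(x_w)=x_{w'}$, so $h_1,h_2\in\G$. Since $g_w=h_1h_2$ and $g_{w'}=h_2h_1$, the words are cyclic permutations of each other.
\end{proof}

The next lemma turns orbit segments into elements of $\G$. Call a pair $(x,n)$ \emph{$\zeta$-good} if $\rad(x,n)\ge\zeta$ and $\dist(x,E)\ge\zeta$.

\begin{lemma}\label{lem:close}
Fix a system $\G$, $\zeta>0$ and $0<\eta<1/4$. There are $M$ and a finite collection of branches with the following property. If $(x,n)$ is $\zeta$-good, with branch $G$, and $n\ge M$, then there are $u,v$ in the collection such that
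\[
v(B(0,R_0))\subset B(x_n,\eta\zeta),\qquad g=u\circ G\circ v\in\G,\qquad|g'(0)|\asymp|Df^n(x)|^{-1}.
\]
\end{lemma}

\begin{proof}
By (F6) and compactness, finitely many branches $v$ suffice for the first condition.

Let $F$ be the set of points of $J$ which no locally defined branch sends into $V$. Since $f^j(V)\supset J$ for some $j$, the set $F$ consists of critical values of $f^j$ and is finite. It contains the non-critical preimages of its points, so $F\subset E$. By compactness there are $\zeta'>0$ and finitely many branches $u$ such that, whenever $x\in J$ and $\dist(x,E)\ge\zeta$, one of them maps $B(x,2\zeta')$ into $V$.

For large $n$, (F2) gives $G(B(x_n,\eta\zeta))\subset B(x,\zeta')$. Then $g\in\G$ by Proposition \ref{prop:scheme}(2), and (F1) gives the estimate for $g'(0)$.
\end{proof}

\subsection{Tail estimates}

Fix $t\in\R$ and define weights
\[
\omega(x,n)=e^{-nP(t)}|Df^n(x)|^{-t},\qquad\omega(w)=e^{-n(w)P(t)}|g_w'(0)|^t .
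\]

\begin{lemma}\label{lem:mass}
For every system and every $j\ge1$, we have $\sum_{|w|=j}\omega(w)\le2^{|t|}$.
\end{lemma}

\begin{proof}
Take a finite set $F$ of at least two words of length $j$. Let $s=\sum_{w\in F}\omega(w)$, $q_w=\omega(w)/s$ and $\bar n=\sum q_wn(w)$. The coding map $F^\N\to J\cap V$ is injective, because the sets $g_w(V)$ are disjoint. Spreading the Bernoulli measure with weights $q_w$ along orbits of $f$ gives an ergodic measure $\mu$. It is a finite-to-one factor of the tower with heights $n(w)$. By Abramov's formula and the distortion bound,
\[
\bar n\,h(\mu)=-\sum q_w\log q_w>0,\qquad\Big|\bar n\,\chi(\mu)+\sum q_w\log|g_w'(0)|\Big|\le\log2 .
\]
Therefore $0\ge\bar n\,(h(\mu)-t\chi(\mu)-P(t))\ge\log s-|t|\log2$.
\end{proof}

By Lemmas \ref{lem:close} and \ref{lem:mass}, $\omega$ is bounded on $\zeta$-good pairs. Applying this to long segments of a repelling orbit outside $E$ shows that $P\ge P_0$, as claimed in Section 2. Also, the fixed point of the map $g$ in Lemma \ref{lem:close} lies outside $E$, so its exponent is in $[\chi_-,\chi_+]$. Hence
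\begin{equation}\label{eq:single}
\omega(x,n)=O\big(e^{-n(P(t)-P_0(t))}\big)\qquad\text{for $\zeta$-good pairs }(x,n).
\end{equation}

Let $\mathcal C(r,\zeta)$ be the set of $\zeta$-good pairs $(x,n)$ for which there is no $r$-regular time $j\in[1/\zeta,n)$ with $x_j\in B(0,\zeta)$.

\begin{lemma}\label{lem:sum}
For $r\le R_0/4$ and $\zeta>0$,
\[
\lim_{L\to\infty}\ \sup_{y\in J}\ \sum_{\substack{(x,n)\in\mathcal C(r,\zeta)\\ x_n=y,\ n\ge L}}\omega(x,n)=0 .
\]
\end{lemma}

\begin{proof}
Take a system of radius $2r$ with $\rho\le\min\{\zeta,r\}/4$, and apply Lemma \ref{lem:close} with $\eta$ small. Write $u\circ G\circ v=g_w$. Then $\omega(w)\asymp\omega(x,n)$ and $n(w)\ge n$. For fixed $y$, the triple $(u,v,w)$ determines $(x,n)$.

Put $x'=G(v(0))$. Suppose that $w=w'w''$ with $n(w')=n(u)+j$ and $1/\zeta\le j<n$. Then $x'_j=g_{w''}(0)\in V$, and $f^{n(u)}\circ g_{w'}$ is a branch on $B(0,2r)$ which sends $x'_j$ to $x'$. By (F3), $x_j\in B(0,\zeta)$ and $\rad(x,j)\ge r$. This is impossible for a pair in $\mathcal C(r,\zeta)$.

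So $|w|$ is bounded independently of $(x,n)$. By Lemma \ref{lem:mass}, the words of bounded length have finite total weight. Our sum is at most a constant times the tail $n(w)\ge L$ of this convergent series.
\end{proof}

We now improve summability to exponential decay. Call a function $\psi(x,n)=an+b\log|Df^n(x)|$, with $a,b\in\R$, \emph{admissible} for $t$ if there is $\gamma>0$ such that, for every $\zeta$,
\[
\omega(x,n)=O(e^{-\gamma n})\qquad\text{for $\zeta$-good pairs with }\psi(x,n)>0 .
\]
By \eqref{eq:single}, the function $\psi=n$ is admissible when $t\in(t_-,t_+)$. A second example will appear in Section 6.

\begin{proposition}\label{prop:tail}
Let $\psi$ be admissible. For every sufficiently small $r$ and every $\zeta>0$ there is $\delta>0$ such that
\[
\sup_{y\in J}\ \sum_{(x,n)\in\mathcal C(r,\zeta),\ x_n=y}\omega(x,n)\,e^{\delta\psi(x,n)}<\infty .
\]
\end{proposition}

\begin{proof}
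Take $2r\le R_0/4$ so small that Lemma \ref{lem:count} holds with $2r$ and $\e=\gamma/4$. Let $L$ be large and let $(x,n)\in\mathcal C(r,\zeta)$. Put $k_0=0$. Let $k_{i+1}$ be the first $r$-regular time for $x$ in $[k_i+L,n)$; if there is none, put $k_{i+1}=n$ and stop. This cuts $(x,n)$ into \emph{blocks} $(x_{k_i},k_{i+1}-k_i)$. All but the last have length at least $L$.

By (F4) and (F5), every block lies in $\mathcal C(2r,\zeta')$, for some $\zeta'>0$ independent of $L$. By (F4), a block of length $l$ has no $2r$-regular time in $[L,l)$. So by Lemma \ref{lem:count}, at most $Cd^Le^{\gamma l/4}$ blocks of length $l\ge L$ end at any given point. By (F1), $\psi\le C_2l$ on a block of length $l$, with $C_2$ independent of $L$.

We bound the sum of $\omega e^{\delta\psi}$ over the blocks of length at least $L$ which end at a given point. First use Lemma \ref{lem:sum} to fix $L$ so that the sum of $\omega$ over these blocks is at most $1/4$. If $C_2\delta\le\gamma/4$, the blocks with $l>L'$ and $\psi>0$ contribute at most $Cd^L\sum_{l>L'}e^{-\gamma l/2}$. Fix $L'$ so that this is at most $1/4$. Finally, decrease $\delta$ so that $e^{C_2\delta L'}\le2$. The remaining blocks then contribute at most $1/2$, so the sum is at most $3/4$.

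The corresponding sum over blocks of length less than $L$ is bounded. The weight $\omega e^{\delta\psi}$ is multiplicative over blocks. Summing over the last block, then the one before it, and so on, we obtain the bound $C\sum_{i\ge0}(3/4)^i$.
\end{proof}

\begin{proposition}\label{prop:capture}
Let $r$ be sufficiently small, and let $\G$ be a system of radius $R=r/20$ with $\rho\le r/20$.
\begin{enumerate}
\item If $\psi$ is admissible, then $\sum_{a\in\A}\omega(a)\,e^{\delta\psi(g_a(0),n(a))}<\infty$ for some $\delta>0$.
\item If $t\in(t_-,t_+)$, then for some $\delta>0$ the sum of $\omega(p,n)$ over the points $p\in\Per_n$ whose orbit is not captured is $O(e^{-\delta n})$.
\end{enumerate}
How small $r$ must be depends only on $f$, $t$ and $\psi$.
\end{proposition}

\begin{proof}
(1) Let $x=g_a(0)$ and $n=n(a)$. Suppose that some $j\in[1,n)$ is $r$-regular for $x$, with $x_j\in V$. The corresponding branch $G$ is defined on $B(0,2R)$, so $G\in\G$. Also $f^j\circ g_a\in\G$, by Proposition \ref{prop:scheme}(3). This factorises $g_a$, which is impossible. Hence $(x,n)\in\mathcal C(r,\rho)$, and Proposition \ref{prop:tail} applies with $y=0$.

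(2) Put $\gamma=P(t)-P_0(t)>0$. By the definition of $\chi_\pm$, we have $\omega(p,n)\le e^{-\gamma n}$. So by Lemma \ref{lem:per}(3), the orbits containing no point with $\rad\ge r$ contribute $O(e^{-\gamma n/2})$. At the cost of a factor $n$, it remains to sum over uncaptured $p$ with $\rad(p)\ge r$.

Fix a finite $\eta r$-dense subset of $J$, with $\eta$ small. Choose $y$ in it within $\eta r$ of $p$, and put $x=g_p(y)$. By Lemma \ref{lem:per} and (F1), the pair $(y,x)$ determines $p$, the pair $(x,n)$ is $r/4$-good, and $\omega(x,n)\asymp\omega(p,n)$.

Suppose that $j\in[n_1,n)$ is $r$-regular for $x$ and that $x_j\in B(0,\rho/2)$, where $n_1$ is large. By (F3), $p_j\in V$ and $\rad(p,j)\ge r/2$. By (F4), $\rad(p_j)\ge\rad(p,n+j)\ge r/4$. Then $g_{p_j}$ is defined on $B(0,2R)$, so it lies in $\G$ and the orbit is captured. This contradiction shows that $(x,n)\in\mathcal C(r,\zeta)$ for a fixed $\zeta$. Now apply Proposition \ref{prop:tail} with $\psi=n$.
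\end{proof}

\section{Thermodynamic formalism for rational maps}

From now on $f$ is non-integrable. In this section we fix $t\in(t_-,t_+)$ and a system given by Proposition \ref{prop:capture} with $\psi=n$. We have $e^{-Cn(a)}\le|g_a'|\le1$, and $P$ is Lipschitz. So, after decreasing $\delta$, both conclusions of that proposition hold with the same system for all real parameters $s$ near $t$.

\subsection{Transfer operators and the pressure function}

Let $D$ be the closure of $B(0,3\rho)$, and let $\Lip(D)$ be the Banach space of Lipschitz functions on $D$. For $z,s\in\C$ and $k\in\Z$, put
\[
W_w=|g_w'|^s\big(g_w'/|g_w'|\big)^k,\qquad\LL_{z,s,k}\,\phi=\sum_{a\in\A}z^{n(a)}\,W_a\cdot\phi\circ g_a .
\]
By Koebe's theorem, the functions $\NN_w=g_w''/g_w'$ are uniformly bounded on $B(0,4\rho)$. By Proposition \ref{prop:capture}(1), $\LL_{z,s,k}$ is a bounded operator on $\Lip(D)$ which depends holomorphically on $(z,s)$, provided that $|z|<e^{-P(t)+\e}$ and $|\re s-t|<\e$ for a small $\e$.

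The Ruelle--Perron--Frobenius theorem holds for uniformly contracting systems with summable weights of bounded distortion, just as for finite alphabets (see \cite{mu}). We use it in the following form. For $z>0$ and real $s$, the operator $\LL_{z,s,0}$ has a simple eigenvalue $\Lambda(z,s)>0$ with a strictly positive eigenfunction. The rest of its spectrum lies in a strictly smaller disc, and
\[
\Lambda(z,s)^j\asymp\sum_{|w|=j}z^{n(w)}|g_w'(0)|^s .
\]
For general parameters, the spectral radius is at most $\Lambda(|z|,\re s)$ and the essential spectral radius is strictly smaller than this number. Since $n(a)\ge1$,
\begin{equation}\label{eq:mono}
\Lambda(e^uz,s)\ge e^u\Lambda(z,s)\qquad\text{for }u\ge0 .
\end{equation}

\begin{lemma}\label{lem:pressure}
For real $s$ near $t$ we have $\Lambda(e^{-P(s)},s)=1$. Consequently $P$ extends holomorphically to a neighbourhood of $t$.
\end{lemma}

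\begin{proof}
Lemma \ref{lem:mass} gives $\Lambda(e^{-P(s)},s)\le1$. Suppose that the inequality is strict. Then $\Lambda(e^{-P(s)+\e},s)<1$ for some $\e>0$, and so $\sum_{n(w)=n}|\lambda_w|^{-s}=O(e^{n(P(s)-\e)})$. Together with Proposition \ref{prop:capture}(2), this shows that $\sum_{p\in\Per_n}|Df^n(p)|^{-s}$ grows at an exponential rate less than $P(s)$. That contradicts (K).

The eigenvalue $\Lambda$ is holomorphic near $(e^{-P(t)},t)$, and $\partial_z\Lambda>0$ there by \eqref{eq:mono}. The implicit function theorem completes the proof.
\end{proof}

Let $s$ be real and near $t$, let $|z|=e^{-P(s)}$, and let $h$ be the positive eigenfunction of $\LL_{|z|,s,0}$. For $b\in\R$ and $k\in\Z$, put $\xi=b-ik$ and
\[
p_w=|z|^{n(w)}|g_w'|^s\,\frac{h\circ g_w}{h},\qquad\Phi_w=n(w)\arg z+\re(\xi\log g_w').
\]
Define $Q\phi=\sum_ap_a\,\phi\circ g_a$ and $M\phi=\sum_ap_ae^{i\Phi_a}\phi\circ g_a$. Then $Q1=1$, and $M$ is conjugate to $\LL_{z,s+ib,k}$ by multiplication by $h$.

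Let $\Sigma=\A^\N$, with shift $\sigma$ and cylinders $[w]$. We pull functions on $D$ back to $\Sigma$ by the coding map $x\mapsto\lim_jg_{x_1\cdots x_j}(0)$, so that $Q$ and $M$ also act on functions on $\Sigma$. In this section $x_j$ denotes the $j$th letter of $x$. There is an ergodic shift-invariant probability measure $\mu$ on $\Sigma$ with $\mu(wX)=\int_Xp_w\,d\mu$ for all words $w$ and Borel sets $X$. Thus, given any initial word, the conditional probability that a word $v$ comes next is comparable to $p_v(0)$.

Put $\dd_w=\max_D|g_w'|$ and $\dd_\emptyset=1$, so that $\frac12\dd_u\dd_w\le\dd_{uw}\le\dd_u\dd_w$. For $x,y\in\Sigma$, let $\dd(x,y)=\dd_w$, where $w$ is their longest common initial word.

\subsection{Decay estimates}

Fix $b_0\in(0,1)$. We consider frequencies with $|\xi|\ge b_0$, and we require $k=0$ if $J$ lies in a circle. Put $N=\max\{1,|\xi|\}$. Constants may depend on $b_0$, but they are uniform in $\xi$, in $\arg z$ and in $s$ near $t$. We need two rigidity theorems.
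\begin{itemize}
\item[(R)] If an iterate of $f$ has a periodic Poincar\'e function at a repelling fixed point, then $f$ is integrable (Ritt \cite{ritt}; see \cite[Lemma 2]{evs}).
\item[(ES)] If a non-empty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle (Eremenko and van Strien \cite{evs}).
\end{itemize}

\begin{lemma}\label{lem:nli}
There are $c_0,C_0>0$ such that, for every large $m$, there is a finite set $F$ of words of length $m$ with the following property. If $\dd_w\le c_0$, then there are $u,u',v,v'\in F$ for which $\Phi=\Phi_u-\Phi_{u'}$ satisfies
\[
c_0N\dd_w\le|\Phi(x)-\Phi(y)|\le C_0N\dd_w\qquad\text{for all }x\in[wv],\ y\in[wv'].
\]
\end{lemma}

\begin{proof}
We have $\NN_{uw}=(\NN_u\circ g_w)g_w'+\NN_w$. So for each left-infinite word $\mathbf a=\cdots a_2a_1$, the limit $\NN_{\mathbf a}=\lim_j\NN_{a_j\cdots a_1}$ exists uniformly on $B(0,4\rho)$.

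We claim that there is no $x\in D$ at which all the values $\NN_{\mathbf a}(x)$ agree. (This is a form of the rigidity of linear repellers; compare \cite{jx}.) Suppose that $x$ is such a point. Comparing $\NN_{\mathbf aw}(x)$ with $\NN_{\mathbf bw}(x)$ shows that $\NN_{\mathbf a}=\NN_{\mathbf b}$ at every point $g_w(x)$, and hence everywhere. The common function $\NN$ satisfies $\NN=(\NN\circ g_a)g_a'+\NN_a$ for all $a$.

Take letters $a\ne a'$, and let $\kappa$ be the Koenigs coordinate of $g_a$. Then $\kappa''/\kappa'=\NN$. So $\kappa g_a^{-1}\kappa^{-1}$ and $\kappa g_{a'}^{-1}\kappa^{-1}$ are affine maps $A$ and $A'$. They are expanding and have different fixed points. The Poincar\'e function $\kappa^{-1}$ is meromorphic on $\C$ and satisfies
\[
\kappa^{-1}AA'=f^{n(a)+n(a')}\kappa^{-1}=\kappa^{-1}A'A .
\]
The commutator of $A$ and $A'$ is a non-trivial translation, so $\kappa^{-1}$ is periodic. This contradicts (R) and proves the claim. By compactness, there is $c>0$ such that for every large $m$ some finite set of words of length $m$ contains, for each $x\in D$, a pair $u,u'$ with $|\NN_u(x)-\NN_{u'}(x)|\ge c$.

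Next, the maps $\Psi_w=(g_w-g_w(0))/g_w'(0)$ lie in the compact family of normalised univalent maps on $B(0,R)$. Suppose that $J$ lies in no circle. For $\Psi$ in this family and $|\beta|=1$, the function $\re(\beta\Psi)$ is not constant on $J\cap V$, by (ES). The periodic points $x_w$ are dense in $J\cap V$. By compactness, there are $c'>0$ and finitely many of these points such that, for every $(\Psi,\beta)$, the values of $\re(\beta\Psi)$ at two of them differ by at least $2c'$. For large $m$, let $v,v'$ be the first $m$ letters of the codes of these two points. The values on $[v]$ and on $[v']$ then differ by at least $c'$. If $J\subset\R\cup\{\infty\}$, the same holds for real $\Psi$ and $\beta=\pm1$, since $\Psi$ is injective. This suffices, because $\xi$ and all the $g_w$ are then real.

Given $w$, choose $u,u'$ for the point $g_w(0)$. For $x',y'\in\Sigma$, Taylor's theorem gives
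\[
\Phi(wx')-\Phi(wy')=\re\Big(\xi\,(\NN_u-\NN_{u'})(g_w(0))\,g_w'(0)\,\big(\Psi_w(x')-\Psi_w(y')\big)\Big)+O(|\xi|\dd_w^2).
\]
Choose $v,v'$ for $\Psi_w$, with $\beta$ the direction of its coefficient. Since $b_0N\le|\xi|\le N$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:dol}
There are $c,C>0$ such that $\|M^j\phi\|_\infty\le CN^Ce^{-cj}\|\phi\|_{\Lip}$ for all $j\ge1$ and $\phi\in\Lip(D)$.
\end{theorem}

\begin{proof}
Enlarge $C_0\ge1$ so that, for all words $w$ and all $x,y\in\Sigma$,
\[
p_w(x)\le\min\{C_0,e^{C_0\dd(x,y)}\}\,p_w(y),\qquad|p_we^{i\Phi_w}(x)-p_we^{i\Phi_w}(y)|\le C_0N\dd(x,y)\,p_w(y).
\]
Put $B=4C_0$. Fix $m$ as in Lemma \ref{lem:nli}, so large that $q=100^{-m}$ satisfies $Bq\le\min\{1,c_0/40\}$. We replace $\A$ by $\A^m$, and $Q,M$ by their $m$th powers. This is harmless, since $M$ does not increase the supremum norm. Now $F$ is a set of letters, and $\dd_a\le q$ for every letter $a$.

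Put $c_1=\min\{c_0,1/B\}$. Call a word $w$ \emph{tuned} if
\[
c_1e^{-\Gamma}/N\le\dd_w\le c_1/N .
\]
The large constant $\Gamma$ is chosen in Step 3. A small constant $\eta\in(0,1/2)$ is chosen after $\Gamma$.

Say that a bounded function $G>0$ on $\Sigma$ \emph{controls} $\phi$ if $|\phi|^2\le G$ and, whenever $\dd(x,y)\le1/N$,
\begin{equation}\label{eq:cone}
G(x)\le e^{BN\dd(x,y)}G(y),\qquad|\phi(x)-\phi(y)|\le BN\dd(x,y)\,G(y)^{1/2}.
\end{equation}

\emph{Step 1: cancellation.} Suppose that $G$ controls $\phi$, and let $w$ be tuned. We show that there is a letter $v(w)\in F$ with $|M\phi|^2\le(1-\eta)QG$ on $[wv(w)]$.

Take $u,u',v,v'$ from Lemma \ref{lem:nli}. Suppose that the inequality fails at some $x\in[wv]$ and at some $y\in[wv']$. Put $U_a=e^{i\Phi_a(x)}\phi(ax)$ and $U=M\phi(x)$. Then
\[
\sum_ap_a(x)\big(G(ax)-|U_a|^2\big)+\sum_ap_a(x)|U_a-U|^2=QG(x)-|U|^2<2\eta|U|^2 .
\]
All terms on the left are non-negative, and $p_a$ is bounded below for $a\in F$. So for $a\in\{u,u'\}$ and small $\eta$, we have $U_a=(1+O(\sqrt\eta))U$ and $G(ax)\le4|\phi(ax)|^2$. The same holds at $y$. By \eqref{eq:cone}, $|\phi(ax)/\phi(ay)-1|\le2BqN\dd_w$ for these two letters. Comparing $U_u/U_{u'}$ at $x$ and at $y$, we find that
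\[
\big|e^{i(\Phi(x)-\Phi(y))}-1\big|\le O(\sqrt\eta)+10BqN\dd_w\le O(\sqrt\eta)+\tfrac14c_0N\dd_w .
\]
On the other hand, $c_0N\dd_w\le|\Phi(x)-\Phi(y)|\le1$, so the left side is at least $\frac12c_0N\dd_w$. Since $N\dd_w\ge c_1e^{-\Gamma}$, this is a contradiction for small $\eta$.

\emph{Step 2: iteration.} Let $\Omega$ be the union of the cylinders $[wv(w)]$ over all tuned $w$. We show that $G'=(1-\eta1_\Omega)QG$ controls $M\phi$. The bound $|M\phi|^2\le G'$ follows from Step 1 and the Cauchy--Schwarz inequality.

If exactly one of $x,y$ lies in $\Omega$, then $\dd(x,y)\ge\dd_{wv(w)}\ge ce^{-\Gamma}/N$ for some tuned $w$. So for small $\eta$, the function $\log(1-\eta1_\Omega)$ is $N$-Lipschitz with respect to $\dd$. Now let $\dd(x,y)\le1/N$. Since $\dd(ax,ay)\le q\,\dd(x,y)$,
\begin{align*}
\log\big(G'(x)/G'(y)\big)&\le(1+C_0+Bq)N\dd(x,y),\\
|M\phi(x)-M\phi(y)|&\le C_0(1+Bq)N\dd(x,y)\,(QG(y))^{1/2}.
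\end{align*}
As $Bq\le1$ and $QG\le2G'$, these inequalities give \eqref{eq:cone} for $G'$ and $M\phi$.

If $\|\phi\|_{\Lip}\le1$, the constant function $1$ controls $\phi$. Iterating, we obtain sets $\Omega_j$, defined by choices $v_j(w)$, and functions $G_j=(1-\eta1_{\Omega_j})QG_{j-1}$ with $G_0=1$, such that $G_j$ controls $M^j\phi$. Using the identity $\int G\cdot QG'\,d\mu=\int(G\circ\sigma)\,G'\,d\mu$ repeatedly, we get
\begin{equation}\label{eq:prod}
\int|M^n\phi|^2\,d\mu\le\int\prod_{j=1}^n\big(1-\eta1_{\Omega_j}(\sigma^jx)\big)\,d\mu(x).
\end{equation}

\emph{Step 3: counting cancellations.} Let $n\ge C(1+\log N)$, with $C$ large, and let $x\in\Sigma$. For $i\in(n/2,n]$, let $j=j(i)$ be the largest index with $\dd_{x_{j+1}\cdots x_i}\le c_1/N$. Then $1\le j<i$. Call $i$ \emph{ready} if the word $w=x_{j+1}\cdots x_i$ is tuned. Call $i$ \emph{successful} if, in addition, $x_{i+1}=v_j(w)$, in which case $\sigma^jx\in\Omega_j$.

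Put $l_j=-\log\dd_{x_j}\ge\log100$. If $j(i)=j$, then
\[
c_1/N<\dd_{x_{j+2}\cdots x_i}\le2e^{l_{j+1}}\dd_{x_{j+1}\cdots x_i}\le2e^{l_{j+1}}c_1/N .
\]
Hence at most $l_{j+1}$ indices $i$ have $j(i)=j$, and they are all ready unless $l_{j+1}>\Gamma-1$. So the number of indices which are not ready is at most
\[
X=\sum_{j\le n}l_j\,1_{\{l_j>\Gamma-1\}} .
\]
By Proposition \ref{prop:capture}(1), $\sum_ap_a(0)\dd_a^{-\e}<\infty$ for some $\e>0$. Choose $\Gamma$ so large that the conditional expectation of $\exp(\e l_j1_{\{l_j>\Gamma-1\}})$, given $x_1,\dots,x_{j-1}$, is at most $e^{\e/8}$. Then $\mu(X\ge n/4)\le e^{-\e n/8}$. Outside this event there are at least $n/4$ ready indices.

Whether $i$ is ready depends only on $x_1,\dots,x_i$. Given these letters, a ready index is successful with probability bounded below, because $F$ is finite. By comparison with a binomial distribution, there are at least $cn$ successful indices outside a set of measure $O(e^{-cn})$. Each $j$ arises from at most $\Gamma+1$ ready indices. So the right side of \eqref{eq:prod} is $O(e^{-cn})$.

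\emph{Step 4: the uniform bound.} We have $\|M^n\phi\|_{\Lip}\le CN$. The spectral gap of $Q$ on $\Lip(D)$ therefore gives
\[
|M^{2n}\phi|^2\le Q^n(|M^n\phi|^2)\le\int|M^n\phi|^2\,d\mu+CNe^{-cn}\le CNe^{-cn}
\]
on $D$. For $n<C(1+\log N)$, the required bound follows from $\|M^n\phi\|_\infty\le1$.
\end{proof}

We apply this to the sums
\[
Z_n(s,k):=\sum_{n(w)=n}\frac{W_w(x_w)}{|w|}=\sum_{n(w)=n}\frac1{|w|}\,|\lambda_w|^{-s}e^{-ik\arg\lambda_w}.
\]

\begin{proposition}\label{prop:Z}
There is $\e>0$ such that the following hold uniformly for real $s$ with $|s-t|\le\e$.
\begin{enumerate}
\item For $|b|\le\e$, we have $Z_n(s+ib,0)=\frac1ne^{nP(s+ib)}+O(e^{n(P(s)-\e)})$.
\item For each $b_0>0$ there are $c,C>0$ such that $|Z_n(s+ib,k)|\le CN^Ce^{n(P(s)-c)}$ whenever $|b-ik|\ge b_0$. Here $k=0$ if $J$ lies in a circle.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a simple form of Ruelle's argument \cite{rue}. For complex $s$, put
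\[
T_j(z,s,k)=\sum_{|w|=j}z^{n(w)}W_w(x_w),\qquad\text{so that}\qquad\sum_nZ_n(s,k)z^n=\sum_j\frac{T_j(z,s,k)}{j}.
\]
Let $l=\lfloor j/2\rfloor$, $\LL=\LL_{z,s,k}$, $\bar\Lambda=\Lambda(|z|,\re s)$ and $N'=1+|\operatorname{Im}s|+|k|$. If $w$ begins with a word $u$ of length $l$, then $|x_w-g_u(0)|\le100^{-l}$. Also $\sum_{|u|=l}|z|^{n(u)}\|W_u\|_{\Lip}=O(N'\bar\Lambda^l)$. Replacing $x_w$ by $g_u(0)$ gives
\begin{equation}\label{eq:ruelle}
T_j=\sum_{|u|=l}z^{n(u)}(\LL^{j-l}W_u)(g_u(0))+O\big(N'100^{-l}\bar\Lambda^j\big).
\end{equation}

(2) By \eqref{eq:ruelle} and Theorem \ref{thm:dol}, $T_j(z,s+ib,k)=O(N^Ce^{-cj})$ on the circle $|z|=e^{-P(s)}$. Fix a small $\theta>0$. For $j\ge\theta n$, Cauchy's estimate bounds the coefficient of $z^n$ in $T_j$ by $CN^Ce^{nP(s)-cj}$. For $j<\theta n$, we bound it trivially by $Ce^{n(P(s)-\delta)}\Lambda(e^{-P(s)+\delta},s)^j$. If $\theta$ is small, summing over $j$ gives (2).

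(1) Take $k=0$ and $s$ complex and near $t$. We continue $\sum_jT_j/j$ across the circle $|z|=e^{-P(t)}$.

Near $z=e^{-P(t)}$, perturbation theory gives $\LL^j\phi=\Lambda^j\,m(\phi)\,h+O(e^{-cj}\|\phi\|_{\Lip})$. Here $h$ and $m$ are the leading eigenfunction and eigenfunctional, with $m(h)=1$. Since $\|h(g_u(0))-h\circ g_u\|_{\Lip}=O(100^{-l})$,
\[
\sum_{|u|=l}z^{n(u)}h(g_u(0))\,m(W_u)=m(\LL^lh)+O(100^{-l}\bar\Lambda^l)=\Lambda^l+O(100^{-l}\bar\Lambda^l).
\]
So \eqref{eq:ruelle} gives $T_j=\Lambda^j+O(e^{-cj})$ in a small neighbourhood. There $\sum_jT_j/j$ differs from $-\log(1-\Lambda(z,s))$ by a holomorphic function. By Lemma \ref{lem:pressure}, it also differs from $-\log(1-ze^{P(s)})$ by a holomorphic function.

Now let $z_1=e^{-P(t)+i\beta}$ with $e^{i\beta}\ne1$. If $\LL_{z_1,t,0}$ has spectral radius less than $1$, then \eqref{eq:ruelle} shows that $\sum_jT_j/j$ converges uniformly near $(z_1,t)$. Otherwise $M\phi=\upsilon\phi$ for some $\phi\ne0$ and $|\upsilon|=1$. Then $|\phi|\le Q^j|\phi|\to\int|\phi|\,d\mu$, so $|\phi|$ equals its maximum on the limit set. Equality in the triangle inequality at the point $x_a$ gives $e^{i\beta n(a)}=\upsilon$, for every $a$. As the $n(a)$ have no common factor, $\upsilon\ne1$. Moreover $T_j(e^{i\beta}z,s,0)=\upsilon^jT_j(z,s,0)$. So near $(z_1,t)$ the series differs by a holomorphic function from $-\log(1-\upsilon\Lambda(e^{-i\beta}z,s))$, which is itself holomorphic there.

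By compactness of the circle, $\sum_nZ_n(s,0)z^n+\log(1-ze^{P(s)})$ is holomorphic and bounded for $|z|<e^{-P(t)+\e'}$ and $|s-t|<\e'$, for some $\e'>0$. Cauchy's estimate gives (1), with a smaller $\e$.
\end{proof}

\begin{corollary}\label{cor:var}
We have $P''(t)>0$.
\end{corollary}

\begin{proof}
We use a classical argument from the theory of characteristic functions. Since $|Z_n(s,0)|\le Z_n(\re s,0)$, Proposition \ref{prop:Z}(1) gives $\re P(s)\le P(\re s)$ near $t$.

Suppose that $P''(t)=0$. If $P$ is affine near $t$, then the two parts of Proposition \ref{prop:Z} contradict each other for small $b\ne0$. Otherwise, by convexity, the first non-linear term of its Taylor series is $c(s-t)^j$, with $c>0$ and $j\ge4$. At $s=t+\e e^{2\pi i/j}$ we then have
\[
\re P(s)-P(\re s)=c\,\e^j\big(1-\cos^j(2\pi/j)\big)+O(\e^{j+1})>0
\]
for small $\e$. This is again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

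The assertions about $P$ follow from Lemma \ref{lem:pressure} and Corollary \ref{cor:var}, since the slopes of $-P$ lie in $[\chi_-,\chi_+]$. Let $\alpha\in(\alpha_-,\alpha_+)$ and write $t=t_\alpha$. Then $\alpha>0$ and
\[
H:=H(\alpha)=P(t)+t\alpha\ge P(t)-P_0(t)>0 .
\]
The estimates of Section 4 are locally uniform in $t$, so all the estimates below are uniform for $\alpha\in A$.

\subsection{Some auxiliary estimates}

Let $\mathfrak m_n$ be the measure on $\R\times\mathbb S^1$ which, for each word $w$ with $n(w)=n$, places mass $1/|w|$ at the point $(\log|\lambda_w|-n\alpha,\ \lambda_w/|\lambda_w|)$.

\begin{lemma}\label{lem:words}
For some $c>0$, we have $\pi(n,\alpha,I,S)=\mathfrak m_n(I\times S)+O(e^{n(H-c)})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:code}, the primitive words count each captured orbit exactly once. For large $n$, an orbit counted by $\pi$ lies in $\Per_n$, and its points have weight $\omega(p,n)\asymp e^{-nH}$. So the number of uncaptured orbits is $O(e^{n(H-\delta)})$, by Proposition \ref{prop:capture}(2).

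A non-primitive word which contributes to $\mathfrak m_n(I\times S)$ is a power of a word $u$ with $n(u)=n'\le n/2$. The number $\log|\lambda_u|-n'\alpha$ is bounded, so $\omega(u)\asymp e^{-n'H}$. By Lemma \ref{lem:mass}, there are $O(n^2e^{nH/2})$ such words in all.
\end{proof}

\begin{proposition}\label{prop:smooth}
Let $K'\subset\R$ be compact. There are $c>0$ and $q\in\N$ such that, for all smooth $F\ge0$ supported in $K'\times\mathbb S^1$,
\[
\int Fe^{-tx}\,d\mathfrak m_n=\Big(1+O\Big(\frac1n\Big)\Big)\frac{e^{nH}}{\sigma_\alpha\sqrt{2\pi}\,n^{3/2}}\int F\,dx\,d\nu+O\big(\|F\|_{C^q}\,e^{n(H-c)}\big).
\]
If $J$ lies in a circle, we assume that $F$ depends only on $x$.
\end{proposition}

\begin{proof}
Let $\hat F(b,k)=\int F(x,e^{i\vartheta})e^{ibx+ik\vartheta}\,dx\,d\nu$. Integration by parts shows that $\hat F(b,k)=O(\|F\|_{C^q}N^{-q})$. Fourier inversion gives
\[
\int Fe^{-tx}\,d\mathfrak m_n=\frac{e^{tn\alpha}}{2\pi}\sum_{k\in\Z}\int_\R\hat F(b,k)\,e^{ibn\alpha}Z_n(t+ib,k)\,db .
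\]
Choose $b_0\le\e$ so small that $\re P(t+ib)\le P(t)-\sigma_\alpha^2b^2/4$ for $|b|\le b_0$. If $q$ is large, Proposition \ref{prop:Z}(2) shows that the range $|b-ik|\ge b_0$ contributes only to the error term. By Proposition \ref{prop:Z}(1), the remaining range contributes $e^{nH}\int F\,k_n\,dx\,d\nu$, up to a similar error. Here
\[
k_n(x)=\frac1{2\pi n}\int_{-b_0}^{b_0}\exp\Big(ibx+n\big(P(t+ib)-P(t)+ib\alpha\big)\Big)\,db .
\]
Substitute $b=u/\sqrt n$. For $x\in K'$ and $|u|\le n^{1/6}$, the integrand equals
\[
e^{-\sigma_\alpha^2u^2/2}\Big(1+\frac{i}{\sqrt n}\big(ux-\tfrac16P'''(t)u^3\big)+O\Big(\frac{1+u^6}{n}\Big)\Big).
\]
The middle term is odd in $u$, and the range $|u|>n^{1/6}$ is negligible by the choice of $b_0$. Hence $k_n(x)=(1+O(1/n))/(\sigma_\alpha\sqrt{2\pi}\,n^{3/2})$, uniformly on $K'$.
\end{proof}

\subsection{Approximation argument}

Let $K'$ be a compact neighbourhood of $K$, and put $\delta=c/(q+1)$. We mollify the indicator functions of a slightly smaller and a slightly larger window at scale $e^{-\delta n}$, and multiply by $e^{tx}$. This gives smooth functions with
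\[
0\le F_-\le e^{tx}1_{I\times S}\le F_+,\qquad\int(F_+-F_-)\,dx\,d\nu=O(e^{-\delta n}),\qquad\|F_\pm\|_{C^q}=O(e^{q\delta n}).
\]
They depend only on $x$ if $S=\mathbb S^1$. The number $\mathfrak m_n(I\times S)$ lies between the two integrals $\int F_\pm e^{-tx}\,d\mathfrak m_n$. So Proposition \ref{prop:smooth} and Lemma \ref{lem:words} give \eqref{eq:main}, after decreasing $\delta$ if necessary. This proves Theorem \ref{thm:main}.

We have $P(t)\ge\log d-t\alpha_0$, with equality at $t=0$. Hence $P'(0)=-\alpha_0$ and $\alpha_0\in(\alpha_-,\alpha_+)$, which gives Theorem \ref{thm:intro}. Moreover,
\[
H(\alpha_0+u)=\log d-\frac{u^2}{2\sigma_{\alpha_0}^2}+O(|u|^3).
\]
Corollary \ref{cor:clt} follows by applying \eqref{eq:main} with $I=[0,1)$ and $\alpha=\alpha_0+j/n$, and summing over the integers $j$ with $j/(\sigma_{\alpha_0}\sqrt n)\in[a,b]$. \qed

\section{Proof of Theorem \ref{thm:sharp}}

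Suppose that $\chi_-<\alpha<\alpha_-$. The case $\alpha_+<\alpha<\chi_+$ is symmetric, with $t_-$ in place of $t_+$.

Since $P_0\le P\le P_0+\log d$, the equality $t_+=\infty$ would force $\alpha_-=\chi_-$. So $t:=t_+$ is finite. We have $P(s)=-s\chi_-$ for $s\ge t$, and by convexity
\begin{equation}\label{eq:convex}
P(t-\e)\ge P(t)+\e\alpha_-\qquad\text{for }\e\ge0 .
\end{equation}
It follows that $H:=H(\alpha)=P(t)+t\alpha=t(\alpha-\chi_-)>0$.

The function $\psi(x,n)=\log|Df^n(x)|-n\alpha$ is admissible for $t$, because $\omega=e^{-nH-t\psi}$. Choose $r$ so small that Proposition \ref{prop:capture}(1) holds for $\psi$, and that Lemma \ref{lem:per}(3) holds with $\e=H/2$. Fix a corresponding system. Put $Y(w)=-\log|g_w'(0)|-\alpha n(w)$, so that
\begin{equation}\label{eq:Y}
\sum_{a\in\A}\omega(a)\big(1+e^{\delta Y(a)}\big)<\infty,\qquad|Y(uw)-Y(u)-Y(w)|\le\log2 .
\end{equation}
By Lemma \ref{lem:close} and Lemma \ref{lem:per}(1),(2), there is a bounded-to-one map
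\begin{equation}\label{eq:map}
(p,n)\mapsto w,\qquad n(w)=n+O(1),\qquad|g_w'(0)|\asymp|Df^n(p)|^{-1},
\end{equation}
defined for all large $n$ and all $p\in\Per_n$ with $\rad(p)\ge r$. We shall show that $Y$ behaves like a random walk with positive drift, and so is transient.

\begin{lemma}\label{lem:drift}
We have $\Lambda(e^{-P(t)},t)=1$. For the associated measure $\mu$ on $\Sigma$, we have $Y(x_1\cdots x_j)\to+\infty$ almost everywhere.
\end{lemma}

\begin{proof}
For small $\e\ge0$, put $\Lambda_\e=\Lambda(e^{-P(t)-\e\alpha},t-\e)$. This is the leading eigenvalue for the weights $\omega e^{\e Y}$. By \eqref{eq:Y} and dominated convergence, the operator is defined and depends continuously on $\e$ in norm, including at $\e=0$.

Let $\e>0$, $s=t-\e>0$ and $\alpha'=-P'(s)>\alpha$. Then $H(\alpha')=P(s)+s\alpha'\ge H$. By Theorem \ref{thm:main} and Lemma \ref{lem:per}(3), at least $cn^{-3/2}e^{nH(\alpha')}$ points $p\in\Per_n$ have $\rad(p)\ge r$ and $|Df^n(p)|\asymp e^{n\alpha'}$. By \eqref{eq:map}, the series $\sum_we^{-qn(w)}|g_w'(0)|^s$ therefore diverges for every $q<P(s)$. So $\Lambda(e^{-q},s)\ge1$ whenever $P(t)+\e\alpha\le q<P(s)$. Now \eqref{eq:mono} and \eqref{eq:convex} give
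\[
\Lambda_\e\ge e^{\e(\alpha_--\alpha)} .
\]
Since $\Lambda_0\le1$ by Lemma \ref{lem:mass}, we conclude that $\Lambda_0=1$.

Define $y(x)=-\log|g_{x_1}'(\sigma x)|-\alpha n(x_1)$ on $\Sigma$. Its Birkhoff sums are $Y(x_1\cdots x_j)+O(1)$. For $L>0$, the function $y_L(x)=y(x)+\max\{0,-L-Y(x_1)\}$ is bounded below and satisfies $y_L\ge y$. So the leading eigenvalue for the weights $\omega e^{\e y_L}$ is analytic at $\e=0$. Its logarithmic derivative there is $\int y_L\,d\mu$, by first-order perturbation theory. This eigenvalue is at least $\Lambda_\e$ for $\e>0$, so $\int y_L\,d\mu\ge\alpha_--\alpha$.

The positive part of $y$ is integrable by \eqref{eq:Y}. Letting $L\to\infty$ gives $\int y\,d\mu\ge\alpha_--\alpha>0$, and the ergodic theorem completes the proof.
\end{proof}

Fix $B>0$. By Lemma \ref{lem:drift}, for some $j_0$ the set
\[
X=\{x\in\Sigma:\ Y(x_1\cdots x_j)>2B+1\text{ for all }j\ge j_0\}
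\]
has positive measure. For each word $w$, we have $\mu(wX)\ge c\,\omega(w)$. Suppose that $|Y(w)|\le B$. By \eqref{eq:Y}, every initial word of length at least $|w|+j_0$ of a sequence in $wX$ has $Y>B$. So any sequence lies in at most $j_0$ of the sets $wX$ with $|Y(w)|\le B$. Therefore
\[
\sum_{w:\ |Y(w)|\le B}\omega(w)\le j_0/c<\infty .
\]

Let $q_n$ be the number of points $p\in\Per_n$ with $\rad(p)\ge r$ and $\log|Df^n(p)|-n\alpha\in I$. Each of them has weight $\omega(p,n)\asymp e^{-nH}$. Taking $B$ large and using \eqref{eq:map}, we obtain $\sum_nq_ne^{-nH}<\infty$. By Lemma \ref{lem:per}(3), all but $O(e^{nH/2})$ of the orbits counted by $\pi(n,\alpha,I,\mathbb S^1)$ contain more than $\theta n$ of these points. Hence
\[
n\,\pi(n,\alpha,I,\mathbb S^1)\le q_n/\theta+O(ne^{nH/2}),
\]
and the series in Theorem \ref{thm:sharp} converges. The last assertion of the theorem follows because $\sum_nn^{-1/2}$ diverges. \qed

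\end{document}
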